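\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hatc}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Conformal uniformization by domains of prescribed shape}
\author{Claude}
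\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the \emph{Brandt--Harrington theorem} to domains of arbitrary connectivity. Assign a shape to each complementary component of a domain $\Omega\subset\hatc$. If the family of shapes satisfies a \emph{packing condition}, then some conformal map of $\Omega$ turns every component into a point or a homothetic copy of its shape. In particular, the disk in Koebe's circle domain problem can be replaced by any locally connected non-separating continuum other than an arc. The proof starts from the recent solution of Koebe's conjecture. We also show that the theorem fails for certain triples of congruent arcs, and we determine all families of convex shapes for which it holds.
\end{abstract}
\maketitle

\section{Introduction}
There are two classical models for a multiply connected plane domain. The first is the \emph{parallel slit domain}, and every domain is conformally equivalent to one; see \cite[Theorem V.2.1]{Gol69}. The second is the \emph{circle domain}, whose complementary components are closed disks and points. Koebe conjectured in 1908 that this model is also always available. He proved this in finite connectivity, and He and Schramm \cite{HS93} proved it in countable connectivity. Schramm \cite{Sch95} and Esmayli and Rajala \cite{ER} treated domains with fat and spread complementary components, respectively. The general case was recently settled in a preprint of OpenAI.

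\begin{theorem}[\cite{Ope26}]\label{koebe}
Every domain in $\hatc$ is conformally equivalent to a circle domain.
\end{theorem}

In finite connectivity there is nothing special about slits and disks: all shapes can be prescribed, independently of each other. In this paper we study which shapes can be prescribed for \emph{all} domains.

We need some notation. All domains below contain $\infty$, and a conformal map is \emph{normalized} if $f(z)=z+O(1/z)$ at $\infty$. We write $\cC(\Omega)$ for the collection of components of $\hatc\setminus\Omega$, and split it into the point-components $\cC_P(\Omega)$ and the non-trivial components $\cC_N(\Omega)$. A conformal map $f\colon\Omega\to D$ induces a bijection $\hat f\colon\cC(\Omega)\to\cC(D)$. It \emph{preserves types} if $\hat f(\cC_P(\Omega))=\cC_P(D)$. A \emph{shape} is a compact connected set $K\subset\C$ with more than one point and connected complement. A \emph{copy} of $K$ is its image under a homothety $z\mapsto az+b$, $a>0$.

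\begin{theorem}[Brandt \cite{Bra80}, Harrington \cite{Har82}; see {\cite[Theorem 4.1]{Sch95}}]\label{BH}
Let $\Omega$ be finitely connected, and let a shape $K_p$ be given for each $p\in\cC_N(\Omega)$. Then there is a normalized conformal map $f$ on $\Omega$ such that $\hat f(p)$ is a copy of $K_p$ for every $p\in\cC_N(\Omega)$.
\end{theorem}

\begin{definition}\label{universal}
A family $\K$ of shapes is \emph{universal} if for every domain $\Omega$ and every assignment $\cC(\Omega)\ni p\mapsto K_p\in\K$ there is a normalized conformal map $f\colon\Omega\to D$ such that each $\hat f(p)$ is a point or a copy of $K_p$. A shape $K$ is universal if $\{K\}$ is.
\end{definition}

Thus segments are universal, and Theorem \ref{koebe} says that disks are universal. A shape $K$ is \emph{$\tau$-fat} if $\Area(K\cap\D(z,r))\ge\tau r^2$ whenever $z\in K$ and $K\not\subset\D(z,r)$. Theorem \ref{koebe} and \cite[Theorem 4.2]{Sch95} together show that uniformly fat families are universal. To our knowledge, no shape of zero area other than a segment was known to be universal, even for countably connected domains.

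\begin{definition}
A family $\K$ satisfies the \emph{packing condition} if there is $N\ge1$ such that a closed disk of radius $3$ contains at most $N$ pairwise disjoint copies of members of $\K$ with diameter at least $1$. It satisfies the \emph{strong packing condition} if there is $N$ such that at most $N$ pairwise disjoint copies with diameter at least $1$ can \emph{meet} a disk of radius $1$.
\end{definition}

The following is our main theorem.

\begin{theorem}\label{main}
Every family $\K$ that satisfies the packing condition is universal. If $\Omega$ is a circle domain, then the map $f$ in Definition \ref{universal} can be chosen so that $\hat f(\cC_P(\Omega))\subset\cC_P(D)$. If in addition $\K$ satisfies the strong packing condition, then $f$ can be chosen to preserve types.
\end{theorem}

Theorem \ref{koebe} is used only to replace $\Omega$ by a circle domain. For countably connected domains, for example, \cite{HS93} can be used instead.

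The packing condition holds for many shapes. A \emph{triod} is a homeomorphic image of the union $T_0$ of the segments joining $0$ to the cube roots of unity. Following \cite{ER}, an \emph{$H$-quasitripod} is the image of $T_0$ under an embedding $\phi$ such that $|x-y|\le|x-z|$ implies $|\phi(x)-\phi(y)|\le H|\phi(x)-\phi(z)|$. A shape $K$ is \emph{$H$-spread} if $K\cap\D(z,r)$ contains an $H$-quasitripod of diameter at least $r/H$ for all $z\in K$ and $0<r<\diam K$.

\begin{proposition}\label{examples}
The packing condition holds in each of the following cases.
\begin{enumerate}
\item There is $c>0$ such that $\Area(K)\ge c(\diam K)^2$ for all $K\in\K$.
\item There is $H$ such that each $K\in\K$ contains an $H$-quasitripod of diameter at least $\diam(K)/H$.
\item $\K=\{K\}$, where $K$ contains a triod.
\item $\K=\{K\}$, where $K\cap g(K)\ne\emptyset$ for all homotheties $g$ sufficiently close to the identity.
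\end{enumerate}
Uniformly fat and uniformly spread families satisfy the strong packing condition. Both conditions are preserved under finite unions of families.
\end{proposition}

A locally connected continuum without triods is an arc or a Jordan curve; see \cite[Chapter VIII]{Nad92}. We therefore obtain the first corollary below. The second follows by composing two conformal maps.

\begin{corollary}
Every shape that contains a triod or has positive area is universal. In particular, every locally connected shape other than an arc is universal.
\end{corollary}

\begin{corollary}
Suppose that $\Omega$ has a type-preserving conformal map onto a circle domain, and that each $K_p$ is $\tau$-fat or $H$-spread, with $\tau$ and $H$ fixed. Then there is a type-preserving conformal map $f$ on $\Omega$ such that $\hat f(p)$ is a copy of $K_p$ for every $p\in\cC_N(\Omega)$.
\end{corollary}

The last corollary applies to the domains of \cite[Theorem 1.3 and Corollary 1.6]{ER}, and so it establishes the extension proposed in the introduction of \cite{ER}.

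Some condition on the shapes is needed. Call $\K$ \emph{uniformly non-collinear} if there is $\kappa>0$ such that the convex hull of each $K\in\K$ contains a disk of radius $\kappa\diam K$. This is equivalent to the condition of Li and Rajala \cite{LR26}, and it follows from the packing condition (Lemma \ref{basic}). The next theorem shows that it is necessary for universality, except in the case of parallel slits, and that it is not sufficient.

\begin{theorem}\label{negative}
In each of the following cases $\K$ is not universal, and there is a countably connected counterexample.
\begin{enumerate}
\item $\K$ is not uniformly non-collinear and does not consist of parallel segments.
\item $\K=\{K,\omega K,\omega^2K\}$, where $\omega=e^{2\pi i/3}$ and $K$ is the graph of an $\eta$-Lipschitz function on $[0,1]$. Here $\eta>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

Uniformly non-collinear convex shapes are uniformly fat. Hence the convex case has a complete answer.

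\begin{corollary}
A family of convex shapes is universal if and only if it is uniformly fat or consists of parallel segments.
\end{corollary}

Our approximation scheme is that of Schramm \cite{Sch95}. His argument needs the diameters of the target components to be square summable, and this fails for thin shapes. The remedy is to give weight zero to components that are overshadowed by larger ones, and to recover the loss from detours. This idea is due to Esmayli and Rajala \cite{ER}. Li and Rajala \cite{LR26} showed that non-collinearity can replace quasitripods in it. Both papers apply the idea in the source of a map onto a circle domain, and both assume the strong form of packing. That form fails already for the letter T, whose copies can be stacked along their bars with geometrically decreasing sizes. We apply the idea in the target, and prove the estimate that we need by a short induction under the packing condition alone.

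Slits with varying directions are studied in \cite{MM96,FW00}, and we claim no novelty for Theorem \ref{negative} when all the shapes are segments. See \cite{Nta26} for a survey of the area. We do not know whether \emph{every} single shape is universal. The remaining shapes have zero area, contain no triod, and can be moved off themselves by homotheties arbitrarily close to the identity. A circular arc and the letter V are examples.

Section \ref{s2} sets up the transboundary modulus. In Section \ref{s3} we deduce Theorem \ref{main} from two estimates, Theorem \ref{estimate} and Proposition \ref{circle}. These are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} contains the counterexamples, and Section \ref{s7} the proof of Proposition \ref{examples}.

\section{Transboundary modulus}\label{s2}
We need Schramm's modulus \cite{Sch95} only in finite connectivity, where the following version is convenient. Let $\cP$ be a finite collection of pairwise disjoint shapes, and let $D=\hatc\setminus\bigcup\cP$. A \emph{route} is a path $\gamma$ in $\C$, defined on any interval, such that $\gamma$ is locally rectifiable in $D$ and $\gamma^{-1}(\bigcup\cP)$ has finitely many components. These components are the \emph{visits} of $\gamma$. During each visit, $\gamma$ stays in one member of $\cP$. We denote the image of $\gamma$ by $|\gamma|$.

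A \emph{metric} $\rho$ consists of a non-negative Borel function on $D\cap\C$ and of numbers $\rho(P)\ge0$, $P\in\cP$. We set
\[
\ell_\rho(\gamma)=\int_{\gamma\cap D}\rho\,ds+\sum_{\text{visits}}\rho(P),\qquad
E(\rho)=\int_{D\cap\C}\rho^2\,dA+\sum_{P\in\cP}\rho(P)^2 .
\]
Repeated visits are counted separately. Thus $\ell_\rho$ is additive when a route is cut at a time when it is in $D$. The \emph{modulus} $\Mod\Gamma$ of a family of routes is the infimum of $E(\rho)$ over all \emph{admissible} $\rho$, meaning those with $\ell_\rho(\gamma)\ge1$ for all $\gamma\in\Gamma$.

Let $f$ be a homeomorphism of $\hatc$ that fixes $\infty$ and is conformal on $D$. Pulling back a metric $\rho$ as $(\rho\circ f)|f'|$ on $D$ and $\rho(f(P))$ on $\cP$ shows that $\Mod f(\Gamma)=\Mod\Gamma$.

We also use two standard facts about a normalized conformal map $f$ on an arbitrary domain $\Omega$. First, if $\hatc\setminus\Omega\subset\cD(0,R)$, then
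\begin{equation}\label{bound}
f\bigl(\Omega\cap\cD(0,R)\bigr)\cup\bigl(\hatc\setminus f(\Omega)\bigr)\subset\cD(0,2R).
\end{equation}
Second, every neighborhood of $p\in\cC(\Omega)$ contains a Jordan curve $J\subset\Omega\cap\C$ surrounding $p$, and $\hat f(p)$ is the intersection of the closed Jordan domains bounded by the curves $f(J)$. In particular, points and components that approach $p$ have images that approach $\hat f(p)$.

\section{Proof of the main result, Theorem \ref{main}}\label{s3}
In Sections \ref{s3} and \ref{s4}, $C$ denotes constants that depend only on the packing constants. The proof rests on the following estimate.

\begin{theorem}\label{estimate}
Let $\K$ satisfy the packing condition. Let $\cP$ be a finite collection of pairwise disjoint copies of members of $\K$, all of diameter at most $\delta$ and contained in a disk of radius $R$. Then there is a metric $w$, equal to $1$ on $D\cap\C$, such that
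\[
\sum_{P\in\cP}w(P)^2\le CR^2\quad\text{and}\quad\diam|\gamma|\le\ell_w(\gamma)+4\delta\ \text{ for every route }\gamma.
\]
\end{theorem}

We record two consequences of the packing condition.

\begin{lemma}\label{basic}
Let $\K$ satisfy the packing condition with constant $N$.
\begin{enumerate}
\item If $0<r\le R$, then a disk of radius $R$ contains at most $C(R/r)^2$ pairwise disjoint copies of diameter at least $r$.
\item The convex hull of each $K\in\K$ contains a closed disk of radius $\kappa\diam K$, where $\kappa=1/(6N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling, at most $N$ disjoint copies with diameter in $[s,2s]$ meet a disk of radius $s$. Cover the disk of radius $R$ by such disks and sum over $s=2^jr$ to get (1).

For (2), let $\diam K=|x-y|=1$ with $x,y\in K$. Let $h$ be the largest distance from a point of $K$ to the line through $x$ and $y$. If $2h<1/N$, then the translates of $K$ by $0,1/N,\dots,1$ in the perpendicular direction are disjoint, contrary to the packing condition. So the convex hull contains a triangle with area at least $1/(4N)$ and perimeter at most $3$. Its inradius is at least $\kappa$.
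\end{proof}

By Theorem \ref{koebe}, we may assume in the proof of Theorem \ref{main} that $\Omega$ is a circle domain. After scaling, $\hatc\setminus\Omega\subset\cD(0,1)$. Let $B_1,B_2,\dots$ be the disks in $\cC(\Omega)$ and $K_1,K_2,\dots$ their assigned shapes. Let $\Omega_n$ be the complement of the disks $B_j$ with $j\le n$. The list of disks may be finite, and if it is empty we take the identity map. We need the following lower bounds.

\begin{proposition}\label{circle}
\begin{enumerate}
\item Let $p\in\cC(\Omega)$, $\zeta\in\partial p$ and $M>0$. Let $r_p=1$ if $p$ is a point, and let $r_p$ be the radius of $p$ otherwise. There is $0<r<r_p$ such that for all large $n$ the routes $\Sp(\zeta,t)\setminus p$, $r<t<r_p$, form a family of modulus greater than $M$ in $\Omega_n$.
\item Let $c$ be the center of $B_j$. The modulus in $\Omega_n$ of the open radial segments from $\partial B_j$ to $\Sp(c,3)$ has a positive lower bound independent of $n\ge j$.
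\end{enumerate}
\end{proposition}

Here $\Sp(\zeta,t)$ is the circle with center $\zeta$ and radius $t$. A full circle is parametrized starting from a point of $\Omega_n$, so each of these routes visits each disk at most once.

\subsection{The approximating maps}
For $j\le n$, choose a closed Jordan domain $K_j^n\supset K_j$ that lies within distance $\diam(K_j)/(2n)$ of $K_j$. A filled level curve of the Green function of $\hatc\setminus K_j$ will do. Since $\diam K_j^n\le2\diam K_j$, Lemma \ref{basic}(1) shows that the family of all the $K_j^n$ satisfies the packing condition.

Theorem \ref{BH} gives normalized conformal maps $f_n\colon\Omega_n\to D_n$ such that $P_j^n=\hat f_n(B_j)$ is a copy of $K_j^n$. Since the boundary curves are Jordan curves, we can extend each $f_n$ to a homeomorphism of $\hatc$. By \eqref{bound}, $f_n(\cD(0,2))\subset\cD(0,4)$. After passing to a subsequence, $f_n$ converges locally uniformly in $\Omega$ to a normalized conformal map $f\colon\Omega\to D$, and each sequence $(P_j^n)_n$ converges in the Hausdorff metric to a set $P_j$. This set is a point or a copy of $K_j$.

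If a Jordan curve $J\subset\Omega$ surrounds $B_j$, then $f_n(J)$ surrounds $P_j^n$. Hence $P_j\subset\hat f(B_j)$. The first two assertions of Theorem \ref{main} will follow from
\begin{equation}\label{goal}
\diam\hat f(p)=0\ \text{ for }p\in\cC_P(\Omega),\qquad\hat f(B_j)\subset P_j\ \text{ for all }j.
\end{equation}

\subsection{The limit components}
Fix $0<\delta<1$. We claim that in every $D_n$,
\begin{equation}\label{upper}
\Mod\{\text{routes in }\cD(0,4)\text{ of diameter at least }5\delta\}\le C\delta^{-2}.
\end{equation}
Apply Theorem \ref{estimate} to those $P_j^n$ whose diameter is at most $\delta$, and put $\rho=w/\delta$ on them. Put $\rho=1$ on the other components, of which there are at most $C\delta^{-2}$ by Lemma \ref{basic}. Finally put $\rho=1/\delta$ on $D_n\cap\cD(0,4)$ and $\rho=0$ on the rest of $D_n$. This metric is admissible and has the required energy.

Let $p\in\cC(\Omega)$ and $\zeta\in\partial p$. By \eqref{upper}, Proposition \ref{circle}(1) and conformal invariance, there is $r=r(\zeta,\delta)>0$ with the following property. For every large $n$ there is $t\in(r,r_p)$ such that
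\begin{equation}\label{short}
\diam f_n\bigl(\Sp(\zeta,t)\setminus p\bigr)<5\delta .
\end{equation}

If $p=\{\zeta\}$, then the curve in \eqref{short} surrounds $f_n(\D(\zeta,r))$. Hence $f(\Omega\cap\D(\zeta,r))$ has diameter at most $5\delta$, and so does $\hat f(p)$. This proves the first part of \eqref{goal}.

Now let $p=B_j$. Let $H_\delta$ be the closed $6\delta$-neighborhood of $P_j$ together with its bounded complementary components. The closure of the arc in \eqref{short} meets $P_j^n$, so for large $n$ both the arc and $P_j^n$ lie in $H_\delta$. Their union separates $f_n(\D(\zeta,r)\setminus B_j)$ from $\infty$. Hence $f(\Omega\cap\D(\zeta,r))\subset H_\delta$. Covering $\partial B_j$ by finitely many such disks, we see that $f(J)\subset H_\delta$ for some Jordan curve $J\subset\Omega$ surrounding $B_j$. Thus $\hat f(B_j)\subset H_\delta$. Since $P_j$ has connected complement, $\bigcap_\delta H_\delta=P_j$. This completes the proof of \eqref{goal}.

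\subsection{Preservation of types}
Assume the strong packing condition, and suppose that $\hat f(B_j)=\{w_0\}$ for some $j$. Let $c$ be the center of $B_j$, let $J_0=\Sp(c,3)$, and fix $m\in\mathbb N$. Choose inductively radii $s_l$ and Jordan curves $J_l\subset\Omega$ surrounding $B_j$, for $1\le l\le m$, so that
\[
f(J_{l-1})\text{ surrounds }\cD(w_0,2s_l)\quad\text{and}\quad f(J_l)\subset\D(w_0,s_l).
\]
For large $n$ the same holds with $f_n$ in place of $f$. Then the annuli $A_l=\{s_l\le|z-w_0|\le2s_l\}$ are disjoint, and no $P_i^n$ meets two of them.

Consider the components $P_i^n$ that meet $A_l$. Apply Theorem \ref{estimate}, with $R=3s_l$ and $\delta=s_l/8$, to those of diameter at most $s_l/8$. Put $\rho_l=2w/s_l$ on these components and on $A_l\cap D_n$. For large $n$, each of the remaining components contains a copy of a member of $\K$ that has diameter at least $s_l/16$ and meets $\D(w_0,3s_l)$. So there are at most $C$ of them, and we put $\rho_l=1$ on them. Elsewhere let $\rho_l=0$.

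Then $E(\rho_l)\le C$, and every route that crosses $A_l$ has $\rho_l$-length at least $1$. The metric $m^{-1}\sum_l\rho_l$ has energy at most $C/m$. It is admissible for the images under $f_n$ of the segments in Proposition \ref{circle}(2). For large $m$ this is a contradiction. Theorem \ref{main} is thus reduced to Theorem \ref{estimate} and Proposition \ref{circle}.

\section{Proof of Theorem \ref{estimate}}\label{s4}
The choice $w(P)=\diam P$ would give the length estimate, but not the bound on $\sum w(P)^2$. As in \cite{ER}, we give weight zero to many components and show that a route gains nothing by using them. Let $\kappa$ be as in Lemma \ref{basic}, and put $\varepsilon=\kappa^2/2000$.

\subsection{Detours}
\begin{lemma}\label{detour}
Let $P$ be a continuum of diameter $d$ whose convex hull contains $\cD(c,\kappa d)$. Let $\gamma$ be a path in $\cD(c,2d)\setminus P$ that has endpoints $x,y\in\Sp(c,2d)$ and meets $\D(c,\kappa d/3)$. Then there is $z\in|\gamma|$ with
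\[
|x-z|+|z-y|\ge|x-y|+\kappa^2d/25 .
\]
\end{lemma}
\begin{proof}
Let $h=\kappa d/3$, and suppose that every point of $\gamma$ is at distance less than $h$ from the segment $[x,y]$. Then $c$ is at distance less than $2h$ from $[x,y]$, so $x\ne y$. The convex hull of $P$, and hence $P$ itself, has points on both sides of the line through $x$ and $y$ at distance more than $h$ from it. Join two such points to $\Sp(c,2d)$ by segments pointing perpendicularly away from the line. Together with $P\subset\cD(c,d)$, these segments form a continuum in $\cD(c,2d)$ that joins the two arcs of $\Sp(c,2d)\setminus\{x,y\}$ and misses $\gamma$. This is impossible.

So some $z\in|\gamma|$ is at distance at least $h$ from $[x,y]$. Let $g=|x-z|+|z-y|-|x-y|$. The distance from $z$ to $[x,y]$ is at most the semi-minor axis $\frac12(2g|x-y|+g^2)^{1/2}$ of the ellipse through $z$ with foci $x,y$. Since $|x-y|\le4d$, this is less than $h$ if $g<\kappa^2d/25$.
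\end{proof}

\subsection{Good and bad components}
Let $\cR_1=\cP$. If $\cR_k\ne\emptyset$, choose $Q_k\in\cR_k$ of largest diameter $d_k$, and choose $c_k$ so that the convex hull of $Q_k$ contains $\cD(c_k,\kappa d_k)$. Then $Q_k\subset\cD(c_k,d_k)$. Define
\begin{align*}
\cG_k&=\{P\in\cR_k:\ \diam P\ge\varepsilon d_k,\ P\cap\cD(c_k,9d_k)\ne\emptyset\},\\
\cB_k&=\{P\in\cR_k:\ \diam P<\varepsilon d_k,\ P\cap\cD(c_k,2\varepsilon d_k)\ne\emptyset\},
\end{align*}
and $\cR_{k+1}=\cR_k\setminus(\cG_k\cup\cB_k)$. Since $Q_k\in\cG_k$, we have $\cR_{L+1}=\emptyset$ for some $L$. Put
\[
w=24d_k\ \text{ on }\cG_k,\qquad w=0\ \text{ on }\cB_k .
\]

Let $V_k=\cD(c_k,4d_k)$. Suppose that $l>k$ and $V_l\cap V_k\ne\emptyset$. Then $Q_l\subset\cD(c_k,4d_k+5d_l)\subset\cD(c_k,9d_k)$. Since $Q_l$ belongs to neither $\cG_k$ nor $\cB_k$, we get
\begin{equation}\label{sep}
d_l<\varepsilon d_k\quad\text{and}\quad|c_l-c_k|>2\varepsilon d_k-d_l>\varepsilon d_k .
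\end{equation}
It follows that the disks $\D(c_k,\varepsilon d_k/2)$ are pairwise disjoint. They lie in the given disk of radius $R$, so $\sum_kd_k^2\le CR^2$. The members of $\cG_k$ lie in $\cD(c_k,10d_k)$, so $\cG_k$ has at most $C$ members by Lemma \ref{basic}(1). Therefore $\sum_Pw(P)^2\le CR^2$.

\subsection{The length estimate}
We allow an error at each endpoint of a route, measured by the functions
\[
e_k(z)=\max\{d_l:\ l\ge k,\ z\in V_l\},\qquad\max\emptyset=0 .
\]
We have $e_{k+1}\le e_k\le d_k$ everywhere. On $V_k$ we have $e_k=d_k$ and, by \eqref{sep}, $e_{k+1}<\varepsilon d_k$.

\begin{lemma}\label{induction}
Let $\gamma$ be a route from $a\in D$ to $b\in D$ that visits only members of $\cR_k$. Then
\[
|a-b|\le\ell_w(\gamma)+e_k(a)+e_k(b).
\]
\end{lemma}
\begin{proof}
We use downward induction on $k$. If $k=L+1$, then there are no visits and the claim is clear. Assume the claim for $k+1$, and write $c=c_k$, $d=d_k$.

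\emph{Case 1: $\gamma$ visits a member of $\cG_k$.} Cut $\gamma$ just before its first visit and just after its last visit to a member of $\cG_k\cup\cB_k$. The two cut points lie in $D\cap\D(c,11d)$. The inductive hypothesis applies to the two outer pieces $\gamma_1,\gamma_2$ and gives
\[
|a-b|\le\ell_w(\gamma_1)+\ell_w(\gamma_2)+e_{k+1}(a)+e_{k+1}(b)+2d+22d .
\]
The middle piece has $w$-length at least $24d$, so the claim follows.

\emph{Case 2: $\gamma$ visits no member of $\cG_k$.} We may assume that it visits a member of $\cB_k$, since otherwise the inductive hypothesis applies. Every subroute $\gamma'$ of $\gamma$ with endpoints $a',b'\in D$ satisfies
\begin{equation}\label{rough}
|a'-b'|\le\ell_w(\gamma')+e_{k+1}(a')+e_{k+1}(b')+8\varepsilon d .
\end{equation}
Indeed, the members of $\cB_k$ lie in $\D(c,3\varepsilon d)$. If $\gamma'$ visits any of them, we cut it as in Case 1 at two points of that disk. These points are at distance less than $6\varepsilon d$, and $e_{k+1}<\varepsilon d$ at both.

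If $a\in V_k$, then $e_k(a)=d\ge e_{k+1}(a)+8\varepsilon d$, and \eqref{rough} gives the claim. The same holds if $b\in V_k$. So assume that $a,b\notin V_k$.

Then $\gamma$ has a subpath in $\cD(c,2d)$ that has endpoints $x,y\in\Sp(c,2d)$ and meets $\D(c,3\varepsilon d)$. It avoids $Q_k$, so Lemma \ref{detour} gives a point $z$ on it such that
\begin{equation}\label{gain}
|a-x|+|x-z|+|z-y|+|y-b|\ge|a-b|+\kappa^2d/25 .
\end{equation}
Every member of $\cR_k\setminus\cG_k$ that meets $\cD(c,2d)$ has diameter less than $\varepsilon d$. If the time corresponding to $x$, $z$ or $y$ lies in a visit, replace it by a time just before that visit, keeping the three times in weakly increasing order. The resulting points $x',z',y'$ lie in $D\cap V_k$ and are within $\varepsilon d$ of $x,z,y$.

Cut $\gamma$ at these three times and apply \eqref{rough} to the four pieces. The last term in \eqref{rough} contributes $32\varepsilon d$ in total. The values of $e_{k+1}$ at $x',z',y'$ contribute at most $6\varepsilon d$, and passing back to $x,z,y$ costs at most $6\varepsilon d$. With \eqref{gain} we obtain
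\[
|a-b|+\kappa^2d/25\le\ell_w(\gamma)+e_{k+1}(a)+e_{k+1}(b)+44\varepsilon d .
\]
Since $44\varepsilon<\kappa^2/25$, the claim follows.
\end{proof}

To finish the proof of Theorem \ref{estimate}, let $\gamma$ be any route and let $s<t$. If $\gamma([s,t])$ lies in one member of $\cP$, then $|\gamma(s)-\gamma(t)|\le\delta$. Otherwise move $s$ forward and $t$ backward to times when $\gamma$ is in $D$. Each of the two points moves by at most $\delta$ plus an arbitrarily small amount. Since $e_1\le\delta$, Lemma \ref{induction} gives $|\gamma(s)-\gamma(t)|\le\ell_w(\gamma)+4\delta$. \qed

\section{Modulus estimates on circle domains, Proposition \ref{circle}}\label{s5}
These are standard length--area arguments; compare \cite{Sch95} and \cite[Section 5]{ER}. The constants $C$ in this section are absolute.

For (1), choose radii $r_p/2>s_1>s_2>\cdots$ with $s_{l+1}<s_l/4$, so that no disk $B_j\ne p$ meets two of the annuli $A_l=\{s_l\le|z-\zeta|\le2s_l\}$. This is possible because only finitely many disks have diameter at least $s_l/2$, and each $B_j\ne p$ is at positive distance from $\zeta$. Let $r=s_m$, and let $\rho$ be admissible for the family in (1). Integrating the admissibility condition over $s_l<t<2s_l$ gives, for $l\le m$,
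\[
s_l\le\int_{A_l\cap\Omega_n}\rho\,dA+\sum_j\min\{\diam B_j,s_l\}\,\rho(B_j).
\]
The sum is over those $j\le n$ for which $B_j\ne p$ meets $A_l$. Each such disk contains a disk of diameter $\min\{\diam B_j,s_l\}$ inside $\cD(\zeta,3s_l)$. So the squares of these numbers add up to at most $Cs_l^2$. The Cauchy--Schwarz inequality now gives
\[
\int_{A_l\cap\Omega_n}\rho^2\,dA+\sum_j\rho(B_j)^2\ge1/C .
\]
Summing over $l$ yields $E(\rho)\ge m/C$, which exceeds $M$ if $m$ is large.

For (2), let $r_i$ be the radius of $B_i$. Seen from $c$, a disk $B_i$ with $i\ne j$ subtends an angle of at most $\pi r_i/r_j$. Moreover, $\sum_ir_i^2\le1$. If $\rho$ is admissible, then integration over the directions gives
\[
2\pi\le\frac1{r_j}\int_{\D(c,3)\cap\Omega_n}\rho\,dA+\frac{\pi}{r_j}\sum_{i\le n}r_i\rho(B_i)\le\frac{C}{r_j}E(\rho)^{1/2}.
\]
This proves Proposition \ref{circle}, and with it Theorem \ref{main}. \qed

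\section{The need for a condition on the shapes, Theorem \ref{negative}}\label{s6}
All constants in this section are absolute. In both examples we force a limit component to have a shape different from the one assigned to it.

\subsection{Thin shapes}
Let $\K$ be as in Theorem \ref{negative}(1). The \emph{height} of a set is the oscillation of $\im z$ on it. By the triangle estimate in the proof of Lemma \ref{basic}(2), $\K$ contains shapes of arbitrarily small relative width. Universality is invariant under rotations. We may therefore assume that $\K$ contains shapes whose ratio of height to diameter is arbitrarily small, and also a shape $K_*$ that is not a horizontal segment.

For $0<t<1/100$ and $k\ge0$, put $y_k=2^{-k}t$. Let $\Omega_t$ be the domain with complementary components
\[
p=[0,1],\qquad p_k^\pm=[-2y_k,\,1+2y_k]\pm iy_k .
\]
Assign $K_*$ to $p$. Assign to $p_k^\pm$ a shape whose height is at most $y_k$ times its diameter. Suppose that $f=f_t$ is a map as in Definition \ref{universal}. By \eqref{bound}, the sets $X_k^\pm=\hat f(p_k^\pm)$ have height at most $8y_k$, and $f(\Omega_t\cap\cD(0,2))\subset\cD(0,4)$. We show that $\hat f(p)$ is a non-degenerate horizontal segment when $t$ is small. This contradicts the choice of $K_*$.

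For $0<s<1/2$, let $\sigma_s$ be the component of $\Sp(0,s)\cap\Omega_t$ that contains $-s$. Let $\sigma_s'$ be its reflection in the line $\re z=1/2$. Both arcs join $p_k^+$ to $p_k^-$, where $k=k(s)$ is the largest index with $y_k\ge s/\sqrt5$, or $k=0$ if there is no such index. In either case $y_k\le s$.

Let $W_s$ be the part of $\Omega_t$ enclosed by $\sigma_s$, $\sigma_s'$ and $p_k^\pm$. Put $A(s)=\Area f(W_s)$, and let $L(s)$ be the total length of $f(\sigma_s)$ and $f(\sigma_s')$. The sets $W_s$ increase with $s$, and $\sigma_u\cup\sigma_u'\subset W_{2s}\setminus W_s$ for $s<u<2s$. By the Cauchy--Schwarz inequality, for each $s<1/4$ there is $u\in(s,2s)$ with
\begin{equation}\label{la}
L(u)^2\le C\bigl(A(2s)-A(s)\bigr).
\end{equation}
The connected set
\[
Z_u=X_k^+\cup X_k^-\cup f(\sigma_u)\cup f(\sigma_u'),\qquad k=k(u),
\]
separates both $\hat f(p)$ and $f(W_u)$ from $\infty$. Its height is at most $16u+L(u)$, which tends to $0$ with $s$ by \eqref{la}. Hence $\hat f(p)$ lies on a horizontal line $\im z=v$. It remains to show that $\hat f(p)$ is not a point.

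By the Cauchy--Schwarz inequality, there is $x\in(0,1)$ for which $\int_{-y_k}^{y_k}|f'(x+iy)|\,dy\le C\sqrt{y_k}$. Adding the heights of the sets $X_j^\pm$, $j\ge k$, we see that
\begin{equation}\label{strip}
|\im z-v|\le C\sqrt{y_k}\quad\text{on }X_k^\pm .
\end{equation}
Thus $Z_u$ lies in the union of a horizontal strip of width $C\sqrt s$ and two disks of radius $L(u)$ centered in the strip. Every point outside this union can be joined to $\infty$ by a vertical ray that misses it. So the union contains $f(W_u)$, and
\[
A(s)\le C\sqrt s+C\bigl(A(2s)-A(s)\bigr).
\]
It follows that $A(s)\le\theta A(2s)+C\sqrt s$ with an absolute constant $\theta<1$. Iterating, we get $A(s)\le Cs^{2\alpha}$ with an absolute constant $\alpha>0$.

Since $\D(-s,s/4)\subset W_{2s}$, the mean value inequality gives $|f'(-s)|\le Cs^{\alpha-1}$ for $s<1/4$. The same bound holds at $1+s$. Integrating along the real axis, we conclude that
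\begin{equation}\label{ends}
f(-s)\text{ and }f(1+s)\text{ are within }Cs^\alpha\text{ of }\hat f(p),
\end{equation}
uniformly in $t$.

Now let $t\to0$, and use \eqref{la} with $s=\sqrt t$. Then $k(u)=0$ and $L(u)\to0$. Every complementary component of $f_t(\Omega_t)$ is contained in $Z_u$ or separated from $\infty$ by it. By \eqref{strip}, all these components lie within $o(1)$ of a horizontal line. By Carath\'eodory's kernel theorem, every sequential limit of the maps $f_t$ is therefore a normalized conformal map of $\hatc\setminus[0,1]$ onto the complement of a horizontal segment. The only such map is the identity. Fixing a small $s$ in \eqref{ends}, we get $\diam\hat f_t(p)\ge1/2$ for small $t$. This proves Theorem \ref{negative}(1). \qed

\subsection{Three arcs}
Let $\K$ be as in Theorem \ref{negative}(2). The constant $\eta$ will be chosen small, and the constants $C$ do not depend on it.

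\emph{The domain.} Let $T$ be an equilateral triangle centered at $0$, with sides $q_j=\omega^jq_0$ of length $1$, where $q_0$ is horizontal and $j=0,1,2$. For $n\ge0$, let $q_{n+3}$ be the closed disk inscribed in the bounded curvilinear triangle formed by $q_n,q_{n+1},q_{n+2}$. These triangles shrink to a point $p$ that lies in no $q_n$.

If $m<n\le m+3$, then $q_m$ and $q_n$ touch at one point. Choose pairwise disjoint disks of radius less than $\eta$ centered at these contact points, each meeting only the two sets that touch there. Let $p_n\subset q_n$ be a slightly smaller concentric segment or disk. Let $\Omega$ be the domain with complementary components $p,p_0,p_1,\dots$.

In each of the chosen disks, consider the concentric circular arcs that join $p_m$ to $p_n$ in $\Omega$. At the vertices of $T$ we use the arcs that lie outside $T$. Each such family has arbitrarily large classical modulus if $p_m$ and $p_n$ are close enough to $q_m$ and $q_n$. By \eqref{bound}, we can therefore choose the sets $p_n$ so that the following holds. For every normalized conformal map $f$ on $\Omega$, each family contains an arc $\sigma_{mn}$ with
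\begin{equation}\label{neck}
\operatorname{length}f(\sigma_{mn})\le\varepsilon_n:=2^{-n}\eta .
\end{equation}

Assign $\omega^nK$ to $p_n$ and $K$ to $p$. Suppose that $f$ is a map as in Definition \ref{universal}. Since $p_n$ is isolated and non-trivial, $X_n=\hat f(p_n)$ is a copy of $\omega^nK$. It lies in $\cD(0,2)$. Extend $X_n$ by two rays to an entire $\eta$-Lipschitz graph $Y_n$ over the direction $\omega^n$.

If $n-m\in\{1,2\}$, then $Y_m$ and $Y_n$ meet at exactly one point $z_{m,n}$. Any point within distance $h$ of both graphs is within $Ch$ of $z_{m,n}$. In particular, $f(\sigma_{mn})$ lies within $C\varepsilon_n$ of $z_{m,n}$. We follow the triples
\[
\Delta_n=\{z_{n,n+1},\,z_{n,n+2},\,z_{n+1,n+2}\}.
\]

\emph{The first triple.} Here we use the winding number argument familiar from uniqueness proofs for slit maps. For $j=0,1,2$, the arc $X_j$ lies within $C\eta$ of a line $\im(\omega^{-j}z)=a_j$. The side $q_j$ lies on the line $\im(\omega^{-j}z)=b$, where $|b|$ is the inradius of $T$. Put $\bar a=(a_0+a_1+a_2)/3$, and choose $w_0$ so that $\im(\omega^{-j}w_0)=a_j-\bar a$ for all $j$.

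The arcs $\sigma_{01},\sigma_{02},\sigma_{12}$ and parts of $p_0,p_1,p_2$ form a Jordan curve. Take a positively oriented Jordan curve $J\subset\Omega$ just outside it. We can divide $J$ into arcs $J_0,J_1,J_2$ so that on $J_j$,
\[
|\im(\omega^{-j}z)-b|\le C\eta,\qquad\bigl|\im\bigl(\omega^{-j}(f(z)-z-w_0)\bigr)-(\bar a-b)\bigr|\le C\eta .
\]
Suppose that $|\bar a-b|>C\eta$. Then the linear homotopy from $f(z)-z-w_0$ to $\pm z$, with a suitable fixed sign, does not vanish on $J$. So $f(z)-z-w_0$ has winding number $1$ along $J$. This is impossible, because the function is holomorphic outside $J$, including at $\infty$. Hence $|\bar a-b|\le C\eta$, and $\Delta_0$ is within $C\eta$ of the vertex set of an equilateral triangle of side $1$.

\emph{The inductive step.} Fix $n$, and rotate so that the direction $\omega^n$ becomes horizontal. Let $Y_n$ and $Y_{n+3}$ be the graphs of $\varphi$ and $\psi$. Write
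\[
u=z_{n,n+1},\quad v=z_{n,n+2},\quad u'=z_{n+1,n+3},\quad v'=z_{n+2,n+3}.
\]
Thus $\Delta_{n+1}$ is obtained from $\Delta_n$ by replacing $u,v$ with $u',v'$. Put $t_n=\max\{|u-u'|,|v-v'|\}$. Let $I$ be the projection of $X_n$ to the real axis. Let $e_n$ be the Hausdorff distance between $I$ and the interval with endpoints $\re u,\re v$.

The arcs $X_n,X_{n+1},X_{n+2}$ and the images of the three arcs $\sigma$ between them contain exactly one Jordan curve, and this curve surrounds $X_{n+3}$. The curves $Y_{n+1}$ and $Y_{n+2}$ are $1$-Lipschitz graphs $x=\beta_1(y)$ and $x=\beta_2(y)$. The Jordan curve lies in the set
\[
\{x+iy:\ \min_i\beta_i(y)-C\varepsilon_n\le x\le\max_i\beta_i(y)+C\varepsilon_n\}.
\]
So does $X_{n+3}$, since every point outside this set escapes to $\infty$ along a horizontal ray. The functions $x-\beta_i(\psi(x))$ increase with slope at least $1/2$, and they vanish at $\re u'$ and $\re v'$. Moreover, $X_{n+3}$ passes within $C\varepsilon_n$ of $u'$ and of $v'$. Consequently,
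\begin{equation}\label{tips}
\begin{gathered}
\text{the projection of $X_{n+3}$ is within Hausdorff distance $C\varepsilon_n$}\\
\text{of the interval with endpoints $\re u'$, $\re v'$.}
\end{gathered}
\end{equation}

Write $X_{n+3}=g(X_n)$, where $g(z)=\lambda z+\mu$ and $\lambda>0$. By \eqref{tips}, $g$ changes the real part of each point of $X_n$ by at most $h=t_n+e_n+C\varepsilon_n$. In particular, $|\lambda-1|\,|I|\le2h$. For $z=x+i\varphi(x)\in X_n$, the difference $\psi(x)-\varphi(x)$ is within $\eta h$ of
\[
\im(g(z)-z)=(\lambda-1)\varphi(x)+\im\mu .
\]
Hence the oscillation of $\psi-\varphi$ on $I$ is at most $4\eta h$. By \eqref{neck} for $\sigma_{n,n+3}$, we have $|\psi-\varphi|\le C\varepsilon_n$ somewhere on $I$. Since $\re u$ and $\re v$ are within $C\varepsilon_n$ of $I$, both $u$ and $v$ are within $4\eta h+C\varepsilon_n$ of $Y_{n+3}$. Therefore $t_n\le C\eta h+C\varepsilon_n$. For small $\eta$ this gives
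\[
t_n\le C\eta e_n+C\varepsilon_n .
\]

\emph{Conclusion.} We have $e_n\le C$ for $n\le2$. For $n\ge3$, we have $|z_{n,n+1}-z_{n-2,n}|\le t_{n-2}$ and $|z_{n,n+2}-z_{n-1,n}|\le t_{n-1}$. Together with \eqref{tips} at step $n-3$, this gives $e_n\le t_{n-1}+t_{n-2}+C\varepsilon_n$. Summing over $n$, we obtain $\sum_nt_n\le C\eta$ if $\eta$ is small.

So the triples $\Delta_n$ converge to a triple within $C\eta$ of $\Delta_0$. The limit triple lies in $\hat f(p)$, since the arcs $X_n$ approach $\hat f(p)$. But a point or a copy of $K$ in $\cD(0,2)$ lies within $C\eta$ of a line. For small $\eta$ this is a contradiction, and Theorem \ref{negative}(2) follows. \qed

\section{Families of shapes, Proof of Proposition \ref{examples}}\label{s7}
The statement about finite unions is clear. Case (1) follows by comparing areas. Case (2) follows from \cite[Lemma 7.3]{ER}, which states that a disk of radius $Mr$ contains at most $N(M,H)$ pairwise disjoint $H$-quasitripods of diameter at least $r$.

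Suppose that a copy of a $\tau$-fat shape has diameter at least $1$ and meets $\D(z,1)$. Then its intersection with $\D(z,2)$ has area at least $\tau/4$. For an $H$-spread shape, the intersection contains an $H$-quasitripod of diameter at least $1/(2H)$. The same two arguments therefore give the strong packing condition.

For (3) and (4), suppose that $\{K\}$ fails the packing condition. The homotheties $g$ with $g(K)\subset\cD(0,3)$ and $\diam g(K)\ge1$ form a compact set. By the pigeonhole principle, there are $g_1,g_2$ arbitrarily close to the identity such that $K$, $g_1(K)$ and $g_2(K)$ are pairwise disjoint. This contradicts the hypothesis in (4).

In case (3) we use the argument behind Moore's triod theorem. Fix a triod in $K$. Choose disjoint closed disks centered at the free ends of its three legs, each disjoint from the other two legs. If $g_1$ and $g_2$ are close enough to the identity, then each leg of each of the three triods ends in the corresponding disk and misses the other two disks. Follow each leg from the branch point until it first meets its disk, and continue along a radius to the center. This embeds the complete bipartite graph $K_{3,3}$ in the plane, which is impossible. \qed

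\begin{thebibliography}{Ope26}
\bibitem[Bra80]{Bra80} M. Brandt, \emph{Ein Abbildungssatz f\"ur endlich-vielfach zusammenh\"angende Gebiete}, Bull. Soc. Sci. Lett. \L\'od\'z \textbf{30} (1980).
\bibitem[ER]{ER} B. Esmayli and K. Rajala, \emph{Conformal uniformization of domains bounded by quasitripods}, arXiv:2401.08485.
\bibitem[FW00]{FW00} C. H. FitzGerald and F. Weening, \emph{Existence and uniqueness of rectilinear slit maps}, Trans. Amer. Math. Soc. \textbf{352} (2000), 485--513.
\bibitem[Gol69]{Gol69} G. M. Goluzin, \emph{Geometric theory of functions of a complex variable}, Amer. Math. Soc., 1969.
\bibitem[Har82]{Har82} A. N. Harrington, \emph{Conformal mappings onto domains with arbitrarily specified boundary shapes}, J. Analyse Math. \textbf{41} (1982), 39--53.
\bibitem[HS93]{HS93} Z.-X. He and O. Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. (2) \textbf{137} (1993), 369--406.
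\bibitem[LR26]{LR26} C. Li and K. Rajala, \emph{Conformal uniformization of uniformly non-collinear domains}, arXiv:2611.41295.
\bibitem[MM96]{MM96} F. Maitani and D. Minda, \emph{Rectilinear slit conformal mappings}, J. Math. Kyoto Univ. \textbf{36} (1996).
\bibitem[Nad92]{Nad92} S. B. Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, 1992.
\bibitem[Nta26]{Nta26} D. Ntalampekos, \emph{Uniformization problems in the plane: A survey}, arXiv:2603.15098.
\bibitem[Ope26]{Ope26} OpenAI, \emph{Koebe's circle-domain conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[Sch95]{Sch95} O. Schramm, \emph{Transboundary extremal length}, J. Anal. Math. \textbf{66} (1995), 307--329.
\end{thebibliography}
\end{document}
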